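# Stewartson's impulsively started plate and the sharp relaxation rate of Prandtl boundary layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the boundary-layer problem, posed by Stewartson in 1951, for a semi-infinite plate set impulsively in motion. It has a unique monotone solution. This solution is smooth, equals the Rayleigh layer exactly for $x\ge t$, and is not analytic along $x=t$. We find the exact exponent of this singularity and of the approach to the Blasius layer, and we show that the solution attracts all uniformly monotone boundary layers. We also prove that steady layers are globally stable, without smallness or concavity assumptions, with the sharp rate $\exp(-(\Gamma+o(1))t^3)$ and an explicit $\Gamma$.

## 1. Introduction

Consider the Prandtl system with outer flow $1$, for $t,x,y>0$:
$$u_t+uu_x+vu_y=u_{yy},\quad u_x+v_y=0,\quad u|_{y=0}=v|_{y=0}=0,\quad u|_{y=\infty}=1. \tag{1.1}$$
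Two classical solutions are the Rayleigh layer $u_R=\operatorname{erf}(y/(2\sqrt t))$ and the Blasius layer $u_B=f_B'(y/\sqrt x)$. Here $2f_B'''+f_Bf_B''=0$, $f_B(0)=f_B'(0)=0$ and $f_B'(\infty)=1$. Put $\alpha=f_B''(0)\approx0.332$.

*Stewartson's problem* is (1.1) with $u=1$ at $t=0$ and at $x=0$. It asks how the Rayleigh layer turns into the Blasius layer.

### Previous results

Stewartson [10, 11] argued formally that $u=u_R$ for $x\ge t$, and that the leading edge enters through an essential singularity at $x=t$. Formal and numerical studies include Lam–Crocco [6], Tokuda [12], Hall and Watson [3], and Dennis [1]. To my knowledge, existence, uniqueness, regularity and the asymptotics have not been proved. The data are vortex sheets, and the similarity equation is degenerate and forward–backward parabolic. The well-posedness theories of Oleinik [8], Xin–Zhang [13], Xin–Zhang–Zhao [14] and Jia–Lei–Yuan [5] for the inflow problem require data with bounded vorticity.

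For steady solutions, Serrin [9] proved convergence to $u_B$ as $x\to\infty$; the sharp rate is in [4].

The best result I know on dynamic stability of steady layers is due to Guo–Wang–Zhang [2]. They assume that the steady state is concave in Crocco variables, and that tangential derivatives of the data obey small upper bounds. They obtain decay $e^{-\beta t}$, with $\beta$ small, on bounded sets of $y$, and uniform convergence without a rate.

### Setting

Let $Q=(0,\infty)\times(0,X)$, with $X=\infty$ unless stated otherwise. A *monotone solution* is a solution $u\in C^\infty(Q\times[0,\infty))$ of (1.1) with $u_y>0$, such that $u\to1$ and $u_y\to0$ as $y\to\infty$, locally uniformly in $Q$. Its wall shear is $\tau=u_y|_{y=0}$.

Crocco's variables $\eta=u$, $w=u_y$ give
$$\mathsf Yw=w^2w_{\eta\eta},\qquad w_\eta|_{\eta=0}=0,\qquad \mathsf Y:=\partial_t+\eta\partial_x. \tag{1.2}$$
A *layer* is a positive solution $w\in C^\infty(Q\times[0,1))$ of (1.2) that tends to $0$ as $\eta\to1$, locally uniformly in $Q$. Layers correspond one-to-one to monotone solutions through $y=\int_0^u d\eta/w$. (The integral diverges at $u=1$ by Lemma 2.2.)

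We say that $w$ has *data* $w_0(x,\eta)$, $w_1(t,\eta)$, with values in $(0,\infty]$, if $1/w\to1/w_0$ as $t\downarrow0$ and $1/w\to1/w_1$ as $x\downarrow0$. Convergence is in $L^1$ on bounded subsets of $\{\eta\le b\}$, for each $b<1$.

Stewartson's data are $w_0=w_1=\infty$. They are attained whenever, for each $y>0$, $u\to1$ as $t\downarrow0$ and as $x\downarrow0$, uniformly on bounded sets.

The two classical layers are $w_R=R(\eta)/\sqrt t$ and $w_B=B(\eta)/\sqrt x$, where $RR''=-\frac12$ and $BB''=-\frac\eta2$. Both $R$ and $B$ decrease, and the Gaussian tails give
$$R(\eta)\asymp B(\eta)\asymp(1-\eta)\log^{1/2}\frac e{1-\eta}. \tag{1.3}$$
Let $-\mu\approx-1.019$ be the largest zero of $\operatorname{Ai}'$.

### New results

**Theorem 1 (Stewartson's problem).**

(i) There is exactly one monotone solution $u_S$ with data $w_0=w_1=\infty$. It satisfies $u_S(\Lambda t,\Lambda x,\sqrt\Lambda y)=u_S(t,x,y)$ for all $\Lambda>0$. It is nonincreasing in $t$ and $x$, concave in $y$, and at least $\max(u_R,u_B)$.

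(ii) We have $u_S=u_R$ for $x\ge t$, and $u_S>u_R$ for $x<t$, $y>0$. Thus $u_S$ is $C^\infty$, but not analytic, at every point of $\{x=t\}$.

(iii) At the front,
$$\lim_{x/t\uparrow1}\Big(1-\frac xt\Big)\log\big(\sqrt{\pi t}\,\tau_S-1\big)=-\Big(\int_0^\infty\sqrt{\operatorname{erfc}s}\,ds\Big)^2 .$$

(iv) For large times,
$$\lim_{t/x\to\infty}\Big(\frac xt\Big)^3\log\big(\sqrt x\,\tau_S-\alpha\big)=-\frac{\alpha^2\mu^3}{3}.$$

The next result is an unsteady counterpart of Serrin's theorem.

**Theorem 2 (attractor).** Let $u$ be a monotone solution with data $w_0,w_1$, and let $m=\min(t,x)$. Suppose that $0<b\le1$ and that $a=2\max_i\operatorname{ess\,sup}_{\{\eta<b\}}(R/w_i)^2$ is finite. Then
$$b^{3/2}(1+a/m)^{-1/2}\,u_S\le u\le u_S. \tag{1.4}$$
In particular, if the data are bounded below by a positive constant on $\{\eta\le b\}$ for each $b<1$, then $\sup_{y>0}|u/u_S-1|\to0$ as $m\to\infty$. The rate is $O(m^{-1}\log m)$ if $w_i\ge c(1-\eta)$. It is $O(m^{-1})$, which is optimal, if $w_i\ge cR$.

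For two layers $w,\bar w$ put
$$M(t,x)=\int_0^1(1-\eta)\Big|\frac1w-\frac1{\bar w}\Big|d\eta,\qquad F(t,x)=\int_0^1\eta(1-\eta)\Big|\frac1w-\frac1{\bar w}\Big|d\eta .$$
At $t=0$ or $x=0$ these are computed from the data. Computing the area between the graphs of $u$ and $\bar u$ gives $\int_0^\infty|u-\bar u|\,dy\le M$.

**Theorem 3 (global stability with the sharp rate).** Let $X<\infty$ and $1\le p<2$. Let $w,\bar w$ be layers whose data satisfy $c(1-\eta)^p\le w_i,\bar w_i\le CR(\eta)$.

(a) For all $\lambda\ge1$ and $t>0$,
$$\int_0^XM(t,x)dx\le e^{C\lambda^{3/2}}\Big(e^{-\lambda t}\int_0^XM(0,x)dx+\int_0^te^{-\lambda(t-t')}F(t',0)dt'\Big).$$
In particular, the left side is $O(e^{-ct^3})$ if $w_1=\bar w_1$.

In the remaining parts, let $\bar w$ be steady with wall shear $\bar\tau$, and let $w_1=\bar w_1$. Define
$$I(x)=\int_0^x\frac{dx'}{\bar\tau(x')},\qquad \Gamma(x)=\frac{4\mu^3}{27\,I(x)^2}.$$

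(b) For $0<x_1<x_2<X$, $b<1$ and $j\ge0$, as $t\to\infty$,
$$\int_0^{x_2}M(t,x)dx+\|w(t)-\bar w\|_{C^j([x_1,x_2]\times[0,b])}\le e^{-(\Gamma(x_2)-o(1))t^3}.$$

(c) Suppose that $w-\bar w$ does not change sign, and that $\tau\ne\bar\tau$ at points of $Q$ with $x$ arbitrarily small. Then, for each $x\in(0,X)$,
$$\limsup_{t\to\infty}t^{-3}\log|\tau(t,x)-\bar\tau(x)|=-\Gamma(x).$$
If $|\tau-\bar\tau|$ is nonincreasing in $t$, this is a limit.

(d) Suppose, as in [2], that $\bar w_{\eta\eta}\le0$ and that both layers are continuous up to $t=0$ and $x=0$. Then $\sup_{x,y}|u-\bar u|\le Ce^{-ct^3}$.

### Method and scope

The key input is the idea of Jia–Lei–Yuan [5] that (1.2) is hypoelliptic *up to the wall*, with estimates depending only on upper and lower bounds for $w$. We use it in two ways.

First, it makes the rescalings of a single global solution compact. This produces $u_S$ without solving a forward–backward problem.

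Second, it lets us freeze the diffusion coefficient at the wall for large $t$. What remains is the half-space Kolmogorov operator of [5]. Its $|\xi|^{2/3}$ dissipation rate, taken at imaginary frequency, is an Airy eigenvalue, and a Legendre transform turns this into $t^3$.

The limits in Theorem 1(iii) and (iv) were studied formally in [11] and [3], and Airy-type wall modes go back to Lam and Rott [7]. The claim here is to the proofs, not to the formal picture. Uniqueness is proved within the monotone class, and the asymptotics determine exponents but not prefactors.

## 2. Tools

We quote two results from [5].

**(S) Smoothing** ([5, Theorem 1.2], in the quantitative form proved in §5.4 there). Let $w$ be a smooth solution of (1.2) on a box $(t_1,t_2)\times(x_1,x_2)\times[0,b)$, with $N^{-1}\le w\le N$. On a compact subset, which may meet $\eta=0$, each $C^n$ norm of $w$ is bounded in terms of $n$, $N$ and the distance to the other faces of the box.

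**(E) Existence** (a special case of [5, Theorem 1.6]). Let $w^0\asymp1-\eta$ on $[0,\infty)^2\times[0,1)$, with $w^0=1$ for $\eta\le\frac14$ and $w^0=1-\eta$ for $\eta\ge\frac34$. Suppose that $w^0_t,w^0_x,w^0_\eta,w^0_{\eta\eta}$ are bounded and continuous, and that $w^0$ satisfies (1.2) on $\{t=0\}\cup\{x=0\}$. Then there is a layer with data $w^0|_{t=0}$ and $w^0|_{x=0}$.

A *subsolution* is a smooth positive function with $\mathsf Yw\le w^2w_{\eta\eta}$ and $w_\eta|_{\eta=0}=0$. A *supersolution* satisfies the reverse differential inequality and the same wall condition. The following Kato inequality uses the $L^1$ structure exploited in [13, 14, 5].

**Lemma 2.1.** Let $w$ be a subsolution and $\tilde w$ a supersolution for $0\le\eta\le b$. Put $f=(1/\tilde w-1/w)_+$ and $d=(w-\tilde w)_+=w\tilde wf$. Let $\varphi\ge0$ be smooth, with $\varphi|_{\eta=b}=0$ and $\varphi_\eta|_{\eta=0}\le0$. Then, almost everywhere,
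$$\partial_t\int_0^bf\varphi\,d\eta+\partial_x\int_0^b\eta f\varphi\,d\eta\le\int_0^bf\,(\mathsf Y\varphi+w\tilde w\varphi_{\eta\eta})\,d\eta+(|\varphi_\eta|d)\big|_{\eta=b}.$$

*Proof.* With $D=w-\tilde w$ we have $\mathsf Yf\le\mathbf 1_{D>0}D_{\eta\eta}$ almost everywhere. Approximate $\mathbf 1_{D>0}$ by smooth nondecreasing functions of $D$ and integrate by parts. This gives
$$\int_0^b\mathbf 1_{D>0}D_{\eta\eta}\varphi\le-\int_0^bd_\eta\varphi_\eta=\int_0^bd\,\varphi_{\eta\eta}-[d\,\varphi_\eta]_0^b .$$
The contribution from $\eta=0$ is nonpositive. ∎

Take $\varphi=b-\eta$, and call the two integrals on the left $M_b$ and $F_b$. They are locally Lipschitz, and
$$\partial_tM_b+\partial_xF_b\le w(t,x,b),\qquad0\le F_b\le M_b. \tag{2.1}$$

**Lemma 2.2.** Every layer satisfies $w\le R(\eta)(1/t+1/x)^{1/2}$.

*Proof.* Let $A=(1/t+1/x)^{1/2}$. Then $\mathsf YA\ge-A^3/2$. Since $RR''=-\frac12$, the function $RA$ is a supersolution.

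Take $\tilde w=R(\eta)A(t-\varepsilon,x-\varepsilon)$ on $(\varepsilon,T)\times(\varepsilon,L)$. For fixed $b<1$, $f$ vanishes near $t=\varepsilon$ and near $x=\varepsilon$. Hence (2.1) gives
$$\int_\varepsilon^LM_b(T,x)dx\le\int_\varepsilon^T\!\!\int_\varepsilon^Lw(t,x,b)\,dx\,dt .$$
As $b\uparrow1$, the left side increases and the right side tends to $0$. So $f=0$. Let $\varepsilon\to0$. ∎

**Lemma 2.3 (comparison).** Let $w$ be a subsolution and $\tilde w$ a supersolution for $0\le\eta<\beta\le1$, with data $w_i\le\tilde w_i$. Suppose that $w(\cdot,\cdot,b)\to0$ in $L^1$ on bounded subsets of $Q$ as $b\uparrow\beta$. Then $w\le\tilde w$.

*Proof.* Integrate (2.1) over $(\varepsilon,T)\times(\varepsilon,L)$. Let $\varepsilon\to0$, so that the incoming boundary terms vanish. Then let $b\uparrow\beta$. ∎

By Lemma 2.2, every layer satisfies the last hypothesis with $\beta=1$. The same argument, applied in both orders, shows that two layers with equal inflow data satisfy
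$$\int_0^LM(t,x)dx\le\int_0^LM(0,x)dx. \tag{2.2}$$

Fix a smooth positive function $g$ on $[0,1)$, equal to $1$ on $[0,\frac14]$ and to $1-\eta$ on $[\frac34,1)$. For small $c_0>0$ we have $c_0^2g^2(g^2)''\ge-\eta/2$. Therefore
$$\frac{c_0g^2}{\sqrt{1+t}}\quad\text{and}\quad\frac{c_0g^2}{\sqrt{1+x}}\quad\text{are subsolutions.} \tag{2.3}$$

## 3. Construction of the solution and attraction

### One global layer

Let $\theta\in C_c^\infty([0,\infty))$ have small supremum norm, with $\theta(0)=0$ and $\theta'(0)=1$. Put
$$w_0=g+\theta(x)\frac{g^2g''}\eta,\qquad E=w_0^2\partial_\eta^2w_0-\eta\partial_xw_0,$$
$$w^0=w_0+\omega E,\qquad \omega=\frac{\varepsilon tx}{\varepsilon x+t+tx}.$$
The function $E$ is smooth, is supported in $\frac14\le\eta\le\frac34$, and vanishes at $x=0$. The function $\omega$ is Lipschitz, is smooth away from the origin, and vanishes on both axes. It also satisfies $0\le\omega\le\varepsilon$ and $\omega_t(0,x)=1$ for $x>0$.

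Hence $\omega E$ is $C^1$, and its first derivatives vanish on $x=0$. On $t=0$ we have $\mathsf Y(\omega E)=E$. For small $\varepsilon$, therefore, $w^0$ satisfies the hypotheses of (E). Let $w^*$ be the resulting layer. By (2.3) and Lemma 2.3,
$$w^*\ge c_0g^2(1+m)^{-1/2},\qquad m=\min(t,x).$$

### Proof of Theorem 1(i)

The rescalings $w^n=\sqrt n\,w^*(nt,nx,\eta)$ are layers, and
$$c_0g^2(n^{-1}+m)^{-1/2}\le w^n\le R\,(1/t+1/x)^{1/2}.$$
By (S), a subsequence converges in $C^\infty_{\rm loc}(Q\times[0,1))$ to a layer $w_S$. Since $1/w_S\le\sqrt m/(c_0g^2)$, its data are infinite.

By Lemma 2.3, every layer with data satisfies
$$w\le w_S. \tag{3.1}$$
This proves uniqueness, and uniqueness gives $w_S=\sqrt\Lambda\,w_S(\Lambda t,\Lambda x,\eta)$.

Apply (3.1) to $w_R$, to $w_B$, and to the translates $w_S(t+h,x+k,\eta)$ with $h,k>0$. We get $w_S\ge\max(w_R,w_B)$, $\partial_tw_S\le0$ and $\partial_xw_S\le0$. Self-similarity gives $(t\partial_t+x\partial_x)w_S=-w_S/2$. Hence
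$$0\le-w_S\,\partial_\eta^2w_S=-\frac{\mathsf Yw_S}{w_S}\le\frac1{2m}. \tag{3.2}$$
With the wall condition this gives $\partial_\eta w_S\le0$, that is, $\partial_y^2u_S\le0$. The other assertions follow because $w\le\tilde w$ implies $u\le\tilde u$. ∎

### The Rayleigh region

Apply (2.1) to $w=w_S$ and $\tilde w=w_R$. Since $0\le F_b\le M_b$, for $t<L$ we have
$$\frac d{dt}\int_t^LM_b\,dx\le\int_t^Lw_S(t,x,b)\,dx .$$
Both initial data are infinite, so $\int_t^LM_b\,dx\to0$ as $t\downarrow0$. Integrate in $t$ and let $b\uparrow1$. This gives $w_S\le w_R$ for $x\ge t$, and hence equality there. This is the first assertion of Theorem 1(ii).

### Proof of Theorem 2

The upper bound is (3.1). For the lower bound we compare, in the spirit of [9], with a shifted solution whose outer flow is slower. Increasing $a$ slightly and passing to the limit, we may assume $a>0$. The function
$$w^\flat=b\,w_S\big(t+a,(x+a)/b,\eta/b\big),\qquad0\le\eta<b,$$
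solves (1.2). By Lemma 2.2,
$$w^\flat\le R(\eta/b)\sqrt{2/a}\le R(\eta)\sqrt{2/a}.$$
So its data lie below those of $w$, and Lemma 2.3 with $\beta=b$ gives $w^\flat\le w$.

Put $\Lambda=(1+a/m)/b$. Monotonicity, self-similarity and concavity give
$$u\ge b\,u_S\big(t+a,\tfrac{x+a}b,y\big)\ge b\,u_S(\Lambda t,\Lambda x,y)=b\,u_S(t,x,\Lambda^{-1/2}y)\ge b\Lambda^{-1/2}u_S .$$
This is (1.4). For convergence, let $m\to\infty$ and then $b\uparrow1$.

If $w_i\ge c(1-\eta)$, take $b=1-1/m$; then $a=O(\log m)$ by (1.3). If $w_i\ge cR$, take $b=1$. Finally, the solution $u_S(t+1,x+1,y)$ has data $w_i\ge cR$. For $x\ge t$ its wall shear is $\sqrt{t/(t+1)}\,\tau_S$, so the rate $1/m$ is optimal. ∎

## 4. The singularity at the front

Put $\sigma=x/t$ and $\eta=\operatorname{erf}(\zeta/2)$, and write $w_S=w_R\,(1+z(\sigma,\zeta))$. The difference $D=w_S-w_R$ satisfies
$$\mathsf YD=w_R^2D_{\eta\eta}+(w_S+w_R)(\partial_\eta^2w_S)D.$$
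Since $\partial_\zeta=R\partial_\eta$ and $R'=-\zeta/2$, this becomes
$$(\eta-\sigma)z_\sigma=z_{\zeta\zeta}-\tfrac\zeta2z_\zeta-Pz,\qquad z_\zeta|_{\zeta=0}=0, \tag{4.1}$$
where $P(\sigma,\zeta)=-t(w_S+w_R)\partial_\eta^2w_S$.

By $w_S\ge w_B$ and (1.3), there is $\sigma_0\in(0,1)$ with $z(\sigma_0,\cdot)\ge1$. For $\sigma\ge\sigma_0$, Lemma 2.2 and (3.2) give $0\le z\le C$ and $0\le P\le1/\sigma_0$. Also $z=0$ for $\sigma\ge1$.

For $\zeta\in\mathbb R$ put $q(\zeta)=\operatorname{erfc}(\zeta/2)$ and $J(\zeta)=\int_\zeta^\infty\sqrt q$.

**Proposition 4.1.** For every $\zeta_0\ge0$,
$$\lim_{\delta\downarrow0}\delta\log z(1-\delta,\zeta_0)=-J(\zeta_0)^2/4 .$$

The case $\zeta_0=0$ is Theorem 1(iii). Since $z$ is nonincreasing in $\sigma$, the proposition also gives $z>0$ for all $\sigma<1$. This completes Theorem 1(ii).

*Proof.* Extend $z$ and $P$ evenly in $\zeta$. By the wall condition, $z$ remains $C^2$. Let $W$ be a Brownian motion, and define
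$$dV_s=-\tfrac12V_s\,ds+\sqrt2\,dW_s,\qquad V_0=\zeta_0,$$
$$1-\sigma(s)=e^s\Big(\delta-\int_0^se^{-r}q(|V_r|)\,dr\Big). \tag{4.2}$$
Then $\sigma'=\sigma-\operatorname{erf}(|V|/2)$. Let $\vartheta$ be the first time at which $\sigma(s)=\sigma_0$. By Itô's formula and (4.1),
$$z(\sigma(s),V_s)\exp\Big(-\int_0^sP(\sigma(r),V_r)\,dr\Big),$$
stopped at $\vartheta$, is a bounded martingale.

*Upper bound.* Fix $h>0$. For small $\delta$, (4.2) gives $\vartheta>h$. Moreover $z(\sigma(h),V_h)=0$ unless $\int_0^hq(|V_s|)ds<\delta e^h$. So for every $k>0$,
$$z(1-\delta,\zeta_0)\le Ce^{k^2\delta e^h}\,\mathbb E\exp\Big(-k^2\int_0^hq(|V_s|)\,ds\Big).$$

Choose $\psi\in C_c^\infty(\mathbb R)$ with $\psi'(\zeta)^2<q(|\zeta|)$ everywhere and $\psi(\zeta_0)>0$. We can make $\psi(\zeta_0)$ arbitrarily close to $J(\zeta_0)$ by mollifying $(1-\varepsilon)(J(|\zeta|)-\varepsilon)_+$.

Let $\Phi=\exp(-k(1-s/h)\psi(\zeta))$. For large $k$ and $0\le s\le h$,
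$$\Phi^{-1}\big(\partial_s+\partial_\zeta^2-\tfrac\zeta2\partial_\zeta\big)\Phi\le k^2\psi'^2+Ck\,\mathbf 1_{\operatorname{supp}\psi}\le k^2q(|\zeta|).$$
Since $\Phi(h,\cdot)=1$, Itô's formula bounds the expectation above by $\Phi(0,\zeta_0)=e^{-k\psi(\zeta_0)}$. Taking $k=\psi(\zeta_0)/(2\delta e^h)$ gives
$$\limsup_{\delta\downarrow0}\delta\log z(1-\delta,\zeta_0)\le-\tfrac14e^{-h}\psi(\zeta_0)^2.$$
Let $h\to0$ and $\psi(\zeta_0)\to J(\zeta_0)$.

*Lower bound.* Fix $\varepsilon\in(0,1)$ and put $J_\varepsilon=J(\zeta_0-\varepsilon)$. Solve $\xi'=\sqrt{q(\xi)}$ with $\xi(0)=\zeta_0-\varepsilon$. Then $\xi$ increases to infinity, $\xi(r)=O(\log(2+r))$, and
$$\int_0^\infty\xi'^2\,dr=\int_0^\infty q(\xi)\,dr=J_\varepsilon .$$
Set
$$k=\frac{J_\varepsilon}{(1-\varepsilon)\delta},\qquad s_*=\log\frac1{\varepsilon\delta},\qquad\gamma(s)=\varepsilon+\xi(ks).$$

Let $\mathcal E$ be the event that $|V_s-\gamma(s)|\le\varepsilon$ for all $s\le s_*$. On $\mathcal E$ we have $|V_s|\ge\xi(ks)$, so
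$$\int_0^{s_*}q(|V_s|)\,ds\le J_\varepsilon/k=(1-\varepsilon)\delta .$$
By (4.2), $\sigma(s_*)\le0$, and so $\vartheta\le s_*$. The martingale property therefore gives
$$z(1-\delta,\zeta_0)\ge e^{-s_*/\sigma_0}\,\mathbb P(\mathcal E).$$

Let $V^0$ be the same process started at $0$. The event $\{\sup_{s\le s_*}|V^0_s|\le\varepsilon\}$ is invariant under $W\mapsto-W$. By the Markov property, its probability is at least $e^{-C_\varepsilon(1+s_*)}$. The Cameron–Martin formula, this symmetry and $\cosh\ge1$ give
$$\mathbb P(\mathcal E)\ge\exp\Big(-\frac14\int_0^{s_*}\big(\gamma'+\tfrac\gamma2\big)^2ds-C_\varepsilon(1+s_*)\Big).$$
On $[0,s_*]$ we have $\gamma=O(\log\frac1\delta)$. So the integral is at most $kJ_\varepsilon+O(\log^3\frac1\delta)$, and
$$\liminf_{\delta\downarrow0}\delta\log z(1-\delta,\zeta_0)\ge-\frac{J_\varepsilon^2}{4(1-\varepsilon)}.$$
Let $\varepsilon\to0$. ∎

## 5. The sharp large-time rate

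We treat two cases together.

- **Case I.** The layers $w,\bar w$ are as in Theorem 3. Put $s_0=1$ and $t_*=0$.
- **Case II.** $w=w_S$, $\bar w=w_B$ and $X=2$. Put $s_0(x)=x^{-1/2}$ and $t_*=1$.

In both cases $\int_0^XM(0,x)dx<\infty$, and for some $N$,
$$N^{-1}s_0(x)(1-\eta)^2\le w,\bar w\le Ns_0(x)R(\eta)\qquad(t>t_*,\ 0<x<X). \tag{5.1}$$
In Case I, (5.1) follows by comparison with $c_0g^2/\sqrt{1+x}$ and with the supersolution $CR$. In Case II it follows from $w_S\ge w_B$ and Lemma 2.2. In Case II the inflow data agree, since both are infinite.

By (5.1) and (S), all derivatives of $w$ and $\bar w$ are bounded, uniformly in $t\ge2$, on each rectangle $\Pi=[x_1,x_2]\times[0,b]$ with $0<x_1<x_2<X$ and $b<1$. Interpolation between $L^1(\Pi)$ and $C^n(\Pi)$, with $n$ large, gives for all $j\ge0$ and $\varepsilon\in(0,1)$
$$\|(w-\bar w)(t)\|_{C^j(\Pi)}\le C\Big(\int_0^{x_2}M(t,x)dx\Big)^{1-\varepsilon},\qquad t\ge2. \tag{5.2}$$

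### 5.1 Wall profiles

A *profile* is a smooth, positive, nonincreasing function $G$ on $[0,\infty)$ that has $G'(0)=0$ and is constant for large $r$. For an interval $\mathcal I$ and $\kappa>0$, consider the condition
$$AG''+(1-\kappa r)G\le0\qquad\text{for all }A\in\mathcal I,\ r\ge0. \tag{5.3}$$

**Lemma 5.1.**

(a) For each compact interval $\mathcal I\subset(0,\infty)$, (5.3) holds for some profile and some $\kappa$.

(b) For each $\kappa>\mu^{-3/2}$, (5.3) holds for some profile and some interval $\mathcal I$ with $1$ in its interior.

(c) For $0<\kappa<\mu^{-3/2}$ there are $L>0$ and $G\in C^\infty[0,L]$, positive on $[0,L)$, such that $G'(0)=G(L)=0$, $G'(L)<0$, and $G''+(1-\kappa r)G>0$ on $[0,L]$.

*Proof.* (a) Let $A_0=\min\mathcal I$, and take a profile equal to $\cos(r/\sqrt{A_0})$ on $[0,\sqrt{A_0}]$. On that interval (5.3) holds for every $\kappa>0$. Elsewhere it holds for large $\kappa$.

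For the other parts, let $\mathcal P=\partial_r^2+1-\kappa r$ and $H(r)=\operatorname{Ai}(\nu r/\sqrt\mu-\mu)$. Then $H>0$, $H'(0)=0$, $H'<0$ for $r>0$, and
$$\mathcal PH=\big[1-\nu^2+(\nu^3\mu^{-3/2}-\kappa)r\big]H .$$

(b) Choose $\nu>1$ with $\nu^3\mu^{-3/2}<\kappa$. For small $\varepsilon$ we have $\mathcal P(H+\varepsilon)<0$ everywhere. Let $\chi$ be a smooth nonincreasing cutoff, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $G=\chi(r-n)H+\varepsilon$. For $r\ge n$ and $n$ large, $\mathcal PG=o(1)+\varepsilon(1-\kappa r)<0$. So $\mathcal PG<0$ everywhere. Since $G''$ has compact support, (5.3) holds for $A$ near $1$.

(c) Choose $\nu<1$ with $\nu^3\mu^{-3/2}>\kappa$. Take $G=H-\varepsilon$ with $\varepsilon$ small, and let $L$ be its zero. ∎

### 5.2 A weighted estimate

Let $a=w\bar w$, $0\le x'<x''<X$ and $t_0\ge t_*$. Let $s=s_0$, or, if $x'>0$, let $s$ be any smooth positive function on $[x',x'']$.

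**Lemma 5.2.** Suppose that (5.3) holds, and that $\operatorname{dist}(a/s^2,\mathcal I)\le C\eta$ for $t>t_0$ and $x'<x<x''$. Then for $\lambda\ge1$ and $t>t_0$,
$$e^{\lambda t}\int_{x'}^{x''}M(t,x)dx+\int_{t_0}^te^{\lambda t'}F(t',x'')dt'$$
$$\le\exp\Big(\kappa\lambda^{3/2}\int_{x'}^{x''}\frac{dx}s+C\lambda\Big)\Big(e^{\lambda t_0}\int_{x'}^{x''}M(t_0,x)dx+\int_{t_0}^te^{\lambda t'}F(t',x')dt'\Big).$$
The constant $C$ does not depend on $\lambda$ or $t$. If $s=s_0$, it does not depend on $x'$ or $x''$ either.

*Proof.* Put
$$r=\frac{\eta\sqrt\lambda}{s(x)},\qquad K(x)=\int_{x'}^x\Big(\frac{\kappa\lambda^{3/2}}s+C_1\lambda\Big),\qquad\Phi=e^{\lambda t-K(x)}G(r).$$
A direct computation gives
$$e^{K-\lambda t}\Big(\mathsf Y\Phi+a\Phi_{\eta\eta}+\frac{2a|\Phi_\eta|}{1-\eta}\Big)=\lambda\Big[\frac a{s^2}G''+(1-\kappa r)G\Big]+\eta r|G'|\frac{s'}s+\frac{2a\sqrt\lambda\,|G'|}{s(1-\eta)}-C_1\lambda\eta G .$$
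Each of the first three terms on the right is at most $C\lambda\eta$:

- For the first, use (5.3) and the hypothesis on $a/s^2$.
- For the second, $r|G'|$ is bounded and $s'/s$ is bounded above.
- For the third, $|G'|\le Cr$, and $a\le Cs^2(1-\eta)$ by (5.1).

Since $\inf G>0$, the whole expression is nonpositive when $C_1$ is large.

Apply Lemma 2.1 in both orders, with $\varphi=(b-\eta)\Phi$, and add. Since $\Phi_\eta\le0$,
$$\mathsf Y\varphi+a\varphi_{\eta\eta}=(b-\eta)(\mathsf Y\Phi+a\Phi_{\eta\eta})+2a|\Phi_\eta|\le2a|\Phi_\eta|\frac{1-b}{1-\eta}.$$
So the resulting right side is at most
$$2\int_0^b|w-\bar w|\,|\Phi_\eta|\,\frac{1-b}{1-\eta}\,d\eta+(\Phi\,|w-\bar w|)\big|_{\eta=b}. \tag{5.4}$$

Integrate over $(t_0,t)\times(x',x'')$. If $t_0=0$ or $x'=0$, pass to the data at fixed $b$. On this region $\Phi$ and $\Phi_\eta$ are bounded, and $|w-\bar w|\le Ns_0R$ with $s_0$ integrable. Hence the integral of (5.4) tends to $0$ as $b\uparrow1$. The claim follows because $G$ lies between two positive constants. ∎

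By (5.1), the hypothesis on $a/s^2$ holds for $s=s_0$, $t_0=t_*$ and $\mathcal I=[N^{-2}/16,N^2]$. Indeed, $a/s_0^2$ is bounded, and it lies in $\mathcal I$ for $\eta\le\frac12$. Let $\kappa_0$ and $G_0$ be given by Lemma 5.1(a) for this interval.

### 5.3 Upper bounds: Theorem 3(a), (b), (d)

*Part (a).* Apply Lemma 5.2 with $s=s_0$, $x'=0$ and $x''\uparrow X$. This gives the stated inequality. For equal inflow data, choose $\lambda=ct^2$ with $c$ small. We obtain
$$\int_0^XM(t,x)dx\le Ce^{-c't^3}. \tag{5.5}$$
Taking $t_0=1$ and using (2.2) gives (5.5) in Case II as well.

*Part (b), in both cases.* Fix $\kappa>\mu^{-3/2}$ and $0<x_0<x_2$. Take $G$ and $\mathcal I$ from Lemma 5.1(b).

By (5.5) and (5.2), $a(t,x,0)/\bar\tau(x)^2\to1$ uniformly on $[x_0,x_2]$. For $t\ge2$ and $x$ in this interval, $a$ is bounded, and it is uniformly Lipschitz in $\eta\in[0,\frac12]$. Hence Lemma 5.2 applies on $[x_0,x_2]$ with $s=\bar\tau$, for a large fixed $t_0$.

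Apply the lemma on $(0,x_0)$ with $s=s_0$. This bounds the integral of $M$ there and the flux through $x_0$. Then apply it on $(x_0,x_2)$ with $s=\bar\tau$. Using (2.2) at time $t_0$, we get
$$\log\int_0^{x_2}M(t,x)dx\le-\lambda t+\lambda^{3/2}\Big(\kappa_0\int_0^{x_0}\frac{dx}{s_0}+\kappa I(x_2)\Big)+C\lambda .$$

Choose $\lambda=3\Gamma t^2$, where $\Gamma=\Gamma(x_2)$. By the definition of $\Gamma$,
$$(3\Gamma)^{3/2}\mu^{-3/2}I(x_2)=2\Gamma. \tag{5.6}$$
Divide by $t^3$ and let $t\to\infty$. Then let $x_0\to0$ and $\kappa\downarrow\mu^{-3/2}$. The upper limit is at most $-3\Gamma+2\Gamma=-\Gamma$. Together with (5.2), this proves (b).

*Part (d).* The difference $D=w-\bar w$ satisfies
$$\mathsf YD-w^2D_{\eta\eta}+(w+\bar w)|\bar w_{\eta\eta}|D=0 .$$
It vanishes at $x=0$ and at $\eta=1$, and $D_\eta=0$ at the wall. Let
$$\Psi=C\exp\big(-\lambda t+(\kappa_0\lambda^{3/2}+C_1\lambda)x\big)\,G_0(\eta\sqrt\lambda).$$
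The coefficient $w^2$ obeys the same bounds as $a$. So (5.3) gives $\mathsf Y\Psi-w^2\Psi_{\eta\eta}\ge0$ for large $C_1$. For large $C$ we also have $\Psi\ge|D|$ at $t=0$.

The function $\pm D-\Psi-\varepsilon(t+2-\eta)$ is a strict subsolution of the linear equation, and its $\eta$-derivative at the wall is positive. It therefore has no positive maximum on $[0,T]\times[0,x'']\times[0,1]$. Hence $|D|\le\Psi$, and the choice $\lambda=ct^2$ gives $|D|\le Ce^{-c't^3}$.

Since $\bar w$ is nonincreasing in $\eta$, the equations $u_y=w(u)$ and $\bar u_y=\bar w(\bar u)$ give $|u-\bar u|\le y\sup_\eta|D|$. By (5.1), both $1-u$ and $1-\bar u$ are at most $N/y$. Thus $|u-\bar u|^2\le N\sup_\eta|D|$. ∎

### 5.4 Lower bounds: Theorem 3(c) and Theorem 1(iv)

Case II satisfies the hypotheses of (c). Indeed $w_S\ge w_B$, and $\tau_S\ge(\pi t)^{-1/2}>\tau_B$ for small $t$. Moreover $\tau_S-\tau_B$ is nonincreasing in $t$. We prove (c) in both cases.

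Fix $x_2\in(0,X)$. The function $D=|w-\bar w|$ is smooth, has $D_\eta=0$ at the wall, and satisfies
$$\mathsf YD=\bar w^2D_{\eta\eta}+(w+\bar w)w_{\eta\eta}D .$$
Choose $(t_1,x_1)\in Q$ with $x_1<x_2$ and $D(t_1,x_1,0)>0$. By hypothesis, $x_1$ can be taken arbitrarily small. On $[t_1,\infty)\times[x_1,x_2]\times[0,\frac12]$ we have $|(w+\bar w)w_{\eta\eta}|\le C_2$.

**Step 1: a lower bound for the Laplace transform.** By part (b), the integral
$$\hat D(x,\eta)=\int_{t_1}^\infty e^{\lambda t}D\,dt$$
converges together with its derivatives. Integration by parts in $t$ gives
$$\mathcal L\hat D:=\eta\hat D_x-\bar w^2\hat D_{\eta\eta}-(\lambda-C_2)\hat D\ge e^{\lambda t_1}D(t_1,\cdot)\ge0 .$$
Also $\hat D(x_1,\eta)\ge c_1>0$ for small $\eta$, uniformly in $\lambda\ge0$.

Fix $0<\kappa<\mu^{-3/2}$, and take $G$ and $L$ from Lemma 5.1(c). Put $r=\eta\sqrt\lambda/\bar\tau(x)$. On $\Omega=\{x_1\le x\le x_2,\ 0\le r\le L\}$ define
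$$\Psi=\frac{c_1}{2\max G}\,e^{\kappa\lambda^{3/2}(I(x)-I(x_1))}\,G(r).$$
On $\Omega$ we have $\bar w^2/\bar\tau^2=1+O(\lambda^{-1/2})$. So $\mathcal L\Psi$ is a positive multiple of
$$-\lambda\big[G''+(1-\kappa r)G\big]+O(\sqrt\lambda).$$
For large $\lambda$, therefore, $\mathcal L\Psi<0$ on $\Omega$ and $\Psi<\hat D$ at $x=x_1$.

Suppose that $\hat D-\Psi$ vanishes somewhere in $\Omega$, and take a zero with the smallest $x$.

- If $r=L$ there, then $\hat D=0$. Since $\hat D\ge0$, also $\hat D_\eta=0$. As $\Psi_\eta<0$, the difference $\hat D-\Psi$ is negative for slightly smaller $\eta$. This contradicts the choice of $x$.
- If $r<L$, then $(\hat D-\Psi)_\eta=0$ at the zero, including when $\eta=0$. Hence $(\hat D-\Psi)_{\eta\eta}\ge0$ there, and also $(\hat D-\Psi)_x\le0$. This gives $\mathcal L(\hat D-\Psi)\le0$, again a contradiction.

Thus $\hat D>\Psi$ on $\Omega$.

Put $d(t)=|\tau(t,x_2)-\bar\tau(x_2)|$ and $Z(\lambda)=\int_1^\infty e^{\lambda t}d(t)\,dt$. Then $Z(\lambda)=\hat D(x_2,0)+O(e^{C\lambda})$. Let $\lambda\to\infty$, and then let $x_1\to0$ and $\kappa\uparrow\mu^{-3/2}$. We obtain
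$$\liminf_{\lambda\to\infty}\lambda^{-3/2}\log Z(\lambda)\ge\mu^{-3/2}I(x_2).$$
With $\Gamma=\Gamma(x_2)$, $\lambda=3\Gamma T^2$ and (5.6), this reads
$$\int_1^\infty e^{3\Gamma T^2t}\,d(t)\,dt\ge e^{(2\Gamma-o(1))T^3}\qquad(T\to\infty). \tag{5.7}$$

**Step 2: inversion.** Substitute $t=\theta T$. Suppose that $d(t)\le Ce^{-\Gamma't^3}$ for some $\Gamma'>\Gamma$. Since $\max_{\theta\ge0}(3\Gamma\theta-\Gamma'\theta^3)<2\Gamma$, this contradicts (5.7). Together with (b), we get $\limsup t^{-3}\log d(t)=-\Gamma$.

Now suppose that $d$ is nonincreasing. On $[0,\infty)$ the function $3\theta-\theta^3$ attains its maximum $2$ only at $\theta=1$. By (b), the range $|\theta-1|>\varepsilon$ is therefore negligible in (5.7). Hence
$$2\varepsilon T\,e^{3\Gamma(1+\varepsilon)T^3}\,d((1-\varepsilon)T)\ge e^{(2\Gamma-o(1))T^3}.$$
It follows that
$$\liminf_{t\to\infty}t^{-3}\log d(t)\ge-\Gamma\,\frac{1+3\varepsilon}{(1-\varepsilon)^3}.$$
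Letting $\varepsilon\to0$ proves (c).

In Case II we have $\bar\tau=\alpha/\sqrt x$. So $I(1)=2/(3\alpha)$ and $\Gamma(1)=\alpha^2\mu^3/3$. Since $\sqrt x\,\tau_S(t,x)=\tau_S(t/x,1)$, Theorem 1(iv) follows. ∎
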